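\documentclass[journal,onecolumn]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm,bm,enumerate,cite}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{assumption}{Assumption}

\newcommand{\E}{\mathbb{E}}
\newcommand{\reals}{\mathbb{R}}
\newcommand{\normal}{\mathcal{N}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\IR}{\cI_{\mathrm{RS}}}
\newcommand{\MR}{\cM_{\mathrm{RS}}}
\newcommand{\bl}{\bm{\lambda}}
\newcommand{\bk}{\bm{\kappa}}
\newcommand{\one}{\bm{1}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\mmse}{\mathsf{mmse}}
\newcommand{\snr}{\mathsf{snr}}
\DeclareMathOperator{\cov}{\mathsf{Cov}}
\DeclareMathOperator{\var}{\mathsf{Var}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
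\allowdisplaybreaks

\title{The Replica Formula for Compressed Sensing with Orthogonally Invariant Matrices Holds at Every Signal-to-Noise Ratio}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the asymptotic mutual information (MI) and minimum mean-square error (MMSE) of compressed sensing with a right-orthogonally invariant measurement matrix. The limits are those conjectured on the basis of the replica method. The limiting spectrum is arbitrary, subject to convergence of a logarithmic moment, and the signal may be any stationary ergodic process with finite variance. Even for i.i.d.\ signals, earlier proofs for general priors required an i.i.d.\ factor in the matrix or a narrow spectrum. The result is deduced from a finite-length approximation of the MI density that holds for every signal distribution with finite second moment.
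\end{abstract}

\section{Introduction}

A random signal $X^n=(X_1,\dots,X_n)$ is observed through $m$ noisy linear measurements
\begin{align}
Y^m = A X^n + W^m, \label{eq:model}
\end{align}
where $A$ is a known $m\times n$ random matrix, $W^m$ is a standard Gaussian vector, and $A$, $X^n$, $W^m$ are independent. The problem is to find the limits, as $n\to\infty$ with $m=m(n)$, of the normalized MI and MMSE
\begin{align*}
\cI_n \triangleq \frac1n I(X^n;Y^m\mid A), \qquad
\cM_n \triangleq \frac1n \E\big\|X^n-\E[X^n\mid Y^m,A]\big\|^2 .
\end{align*}

Reeves and Pfister \cite{RP} proved that the replica method gives the correct limits when $A$ has i.i.d.\ Gaussian entries and the signal is i.i.d., with a finite fourth moment and a single-crossing property. The replica method makes a much broader prediction \cite{TUK,TCVS}: whenever the right singular vectors of $A$ are uniformly distributed, the limits should be given by a scalar variational formula that depends on $A$ only through its spectrum.

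This paper proves that prediction. No Gaussian structure, high-temperature condition, or restriction on the number of phase transitions is needed, and the signal entries may be dependent.

\subsection{The Replica-Symmetric Prediction}

A stationary signal enters the formula through its information rate in Gaussian noise,
\begin{align*}
I_X(s) \triangleq \lim_{n\to\infty}\frac1n I\big(X^n;\sqrt{s}\,X^n+W^n\big).
\end{align*}
For an i.i.d.\ signal this is the single-letter MI function, and $2I_X'(s)$ is the single-letter MMSE function $\mmse_X(s)$.

The matrix enters through a probability measure $\mu$ on $\reals_+$. All such measures are assumed to satisfy $\int\log(1+\lambda)\,\dd\mu<\infty$. For $s>0$ and a nonnegative function $f$, let
\begin{align}
\Psi_\mu(s) \triangleq \sup_{\tau\ge0}\ \frac12\int\log\frac{1+\tau\lambda}{1+\tau s}\,\mu(\dd\lambda),
\qquad
\cR(f,\mu)\triangleq\inf_{s>0}\big\{f(s)+\Psi_\mu(s)\big\}. \label{eq:Psi}
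\end{align}
We set $\Psi_\mu(\infty)=0$, $I_X(\infty)=\sup_s I_X(s)$, and $I_X'(\infty)=0$.

\begin{definition}
The replica-MI is $\IR(\mu)\triangleq\cR(I_X,\mu)$. If $\mu$ is not a point mass, let $\cS$ be the set of minimizers of $I_X+\Psi_\mu$ on $(0,\infty]$. The lower and upper replica-MMSE are
\begin{align*}
\MR^-(\mu)\triangleq\min_{s\in\cS}2I_X'(s),\qquad \MR^+(\mu)\triangleq\max_{s\in\cS}2I_X'(s).
\end{align*}
\end{definition}

Lemma~\ref{lem:stability} shows that these quantities are well defined. It also shows that if $A$ is replaced by $\sqrt t A$, then $\MR^-=\MR^+$ for all but countably many $t>0$. The exceptional values are the first-order phase transitions.

\subsection{Statement of Main Result}

Let $\mu_n$ be the empirical distribution of the $n$ eigenvalues of $A^TA$.

\begin{assumption}[Orthogonal Invariance]
For every $n\times n$ orthogonal matrix $Q$, the matrices $AQ$ and $A$ have the same distribution.
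\end{assumption}

\begin{assumption}[Limiting Spectrum]
The measures $\mu_n$ converge weakly, in probability, to a nonrandom $\mu$, and $\E\int\log(1+\lambda)\,\dd\mu_n\to\int\log(1+\lambda)\,\dd\mu<\infty$.
\end{assumption}

\begin{assumption}[Ergodic Signal]
The process $\{X_i\}$ is stationary and ergodic, with $\rho\triangleq\E[X_1^2]<\infty$.
\end{assumption}

\begin{theorem}\label{thm:main}
Suppose that Assumptions 1--3 hold.
\begin{enumerate}[(i)]
\item The normalized MI density $\frac1n\imath(X^n;Y^m\mid A)$ converges in $L^1$ to $\IR(\mu)$. In particular,
\begin{align*}
\lim_{n\to\infty}\cI_n=\IR(\mu).
\end{align*}
\item If $\mu$ is not a point mass, then
\begin{align*}
\MR^-(\mu)\le\liminf_{n\to\infty}\cM_n\le\limsup_{n\to\infty}\cM_n\le\MR^+(\mu).
\end{align*}
Hence the MMSE converges to the replica prediction whenever that prediction is unique.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:main} rests on a finite-length result that assumes no structure in the signal. For any distribution of $X^n$, define the \emph{pointwise MI function}
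\begin{align*}
D_x(s)\triangleq\frac1n D_{\mathrm{KL}}\big(\normal(\sqrt s\,x,I_n)\,\big\|\,P_{\sqrt sX^n+W^n}\big),\qquad x\in\reals^n .
\end{align*}
It is non-decreasing in $s$ by data processing, and $\E[D_{X^n}(s)]=\frac1nI(X^n;\sqrt sX^n+W^n)$.

\begin{theorem}\label{thm:finite}
Let $A$ satisfy Assumption 1 with $\mu_n$ nonrandom. Let $X^n$ have any distribution with finite second moment, and put $\snr=\frac1n\E\|AX^n\|^2$. Then
\begin{align*}
\E\Big|\frac1n\imath(X^n;Y^m\mid A)-\cR(D_{X^n},\mu_n)\Big|\le C\,(1+\snr)^{5/4}\,n^{-1/114},
\end{align*}
where $C$ is an absolute constant. If $\|A\|_{\mathrm{op}}\le1$ and $\|X^n\|^2\le Bn$ almost surely, with $B\ge1$, then the right-hand side can be replaced by $CB^{5/4}n^{-1/24}$.
\end{theorem}

\begin{remark}
Suppose that the signal is i.i.d.\ and non-constant, and that $\mu$ is compactly supported and not a point mass. Let $\mathsf R_\mu$ be the R-transform of $\mu$. By Lemmas~\ref{lem:dual} and \ref{lem:stability}, $\IR(\mu)$ is the minimum of
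\begin{align*}
I_X(s)+\frac12\int_0^z\mathsf R_\mu(-w)\,\dd w-\frac{sz}2
\quad\text{over the solutions of}\quad z=\mmse_X(s),\ \ s=\mathsf R_\mu(-z).
\end{align*}
This is the form of the conjecture in \cite{BMMK,LFSW}. For i.i.d.\ $\normal(0,1/n)$ entries with $m/n\to\delta$, one has $\mathsf R_\mu(-z)=\delta/(1+z)$, which gives the formula of \cite{RP}.
\end{remark}

\begin{remark}
A basic example is a uniformly distributed matrix with orthonormal rows and $m/n\to\delta\in(0,1)$. Here Theorem~\ref{thm:main} gives, at every signal power,
\begin{align*}
\lim_{n\to\infty}\cI_n=\min_{0<s\le\delta}\Big\{I_X(s)+\frac\delta2\log\frac\delta s+\frac{1-\delta}2\log\frac{1-\delta}{1-s}\Big\}.
\end{align*}
\end{remark}

\subsection{Related Work}

The replica formula for i.i.d.\ matrices is due to Tanaka \cite{Tanaka} and Guo and Verd\'u \cite{GV}. Its extension to invariant matrices is due to Takeda, Uda, and Kabashima \cite{TUK} and Tulino, Caire, Verd\'u, and Shamai \cite{TCVS}. Reeves \cite{Reeves} postulated a version for dependent signals in terms of their MI in Gaussian noise, and Truong \cite{Truong} gave a replica analysis of Markov signals.

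The Gaussian case was proved in \cite{RP} and, for discrete priors, in \cite{BDMK}. Barbier et al.\ \cite{BKMMZ} treated matrices with independent entries and i.i.d.\ signals with a finite third moment, without a single-crossing condition. For invariant matrices, the closest results are those of Barbier, Macris, Maillard, and Krzakala \cite{BMMK}, for products with an i.i.d.\ Gaussian factor, and of Li, Fan, Sen, and Wu \cite{LFSW}. The latter assume a sub-Gaussian i.i.d.\ signal and a spectrum confined to a sufficiently short interval. In that regime they also obtain almost sure convergence and the TAP equations, which we do not address.

Several of our tools have precedents. Differentiating the invariance of Haar measure is a classical device in random matrix theory \cite{PV}. A recent preprint \cite{OpenAI} uses identities of this type to find the pressure of orthogonally invariant Ising spin glasses, which have no planted signal, at all temperatures. The control of the posterior variance through increments of the MI density is adapted from \cite{RP}. The choice of path in our lower bound is the adaptive interpolation of Barbier and Macris \cite{BM}, and the view of the MI as an approximate solution of a Hamilton--Jacobi equation follows Mourrat \cite{Mourrat}.

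\subsection{Notation}

The letter $C$ stands for an absolute constant that may differ between occurrences. Logarithms are natural, $\|\cdot\|_F$ is the Frobenius norm, and $\one$ is the all-ones vector. We usually write $X$ for $X^n$. The mean of $\mu$ is $\bar\lambda$, and $\mu^L$ is the image of $\mu$ under $\lambda\mapsto\lambda\wedge L=\min(\lambda,L)$.

The MI density is $\imath(X;Y\mid Z)=\log[p(Y\mid X,Z)/p(Y\mid Z)]$. It obeys the chain rule. Since $\E[e^{-\imath}]\le1$, its negative part has mean at most one, so
\begin{align}
\E|\imath|\le\E[\imath]+2. \label{eq:absi}
\end{align}

\section{Overview of Main Steps in Proof}

The posterior distribution and the MI density in \eqref{eq:model} are functions of $X$, $A^TA$, and $A^TW^m\sim\normal(0,A^TA)$. Under Assumption 1 we may therefore condition on the eigenvalues $\bl\in\reals_+^n$ of $A^TA$ and work with the model
\begin{align}
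Y_i=\sqrt{\lambda_i}\,(OX)_i+W_i,\qquad i=1,\dots,n, \label{eq:diag}
\end{align}
where $O$ is a Haar orthogonal matrix independent of $(X,W)$. For the same reason, two observations with spectra $\bl$ and $\bk$, the same $O$, and independent noise are equivalent to one observation with spectrum $\bl+\bk$. We use this coupling whenever two ordered spectra are compared.

For the model \eqref{eq:diag}, define
\begin{gather*}
\imath(\bl)\triangleq\imath(X;Y\mid O),\qquad I(\bl)\triangleq\E[\imath(\bl)],\qquad \epsilon(\bl)\triangleq\tfrac1n\E|\imath(\bl)-I(\bl)|,\\
K\triangleq\cov(OX\mid Y,O),\qquad M_i(\bl)\triangleq\E[K_{ii}].
\end{gather*}

\subsection{A Rotation Identity}

The starting point is an exact relation between the errors along two eigenvectors. It is proved in Section~\ref{sec:channel}.

\begin{lemma}\label{lem:rotation}
If $X$ is bounded, then for all $\bl\in\reals_+^n$ and all $i,j$,
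\begin{align}
M_j-M_i=(\lambda_i-\lambda_j)\,\E\big[K_{ii}K_{jj}+K_{ij}^2\big]. \label{eq:rotation}
\end{align}
\end{lemma}

If the expectation on the right could be replaced by $M_iM_j$, then $1/M_i-\lambda_i$ would not depend on $i$. Thus $M_i$ would equal $\tau/(1+\tau\lambda_i)$ for a single number $\tau$, as it does for a white Gaussian signal of variance $\tau$. This motivates the functions
\begin{align}
z_\mu(\tau)\triangleq\int\frac{\tau}{1+\tau\lambda}\,\dd\mu,\qquad
s_\mu(\tau)\triangleq\frac1{z_\mu(\tau)}-\frac1\tau=\frac{\int\lambda(1+\tau\lambda)^{-1}\dd\mu}{\int(1+\tau\lambda)^{-1}\dd\mu}, \label{eq:zs}
\end{align}
with $s_\mu(0)=\bar\lambda$. The function $z_\mu$ increases strictly from $0$ to $z_\infty\triangleq\int\lambda^{-1}\dd\mu\in(0,\infty]$. Define $\sigma$ on $\reals_+$ by
\begin{align*}
\sigma(z_\mu(\tau))=s_\mu(\tau),\qquad \sigma(z)=1/z\quad\text{for } z\ge z_\infty .
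\end{align*}
For $z<z_\infty$ this is the R-transform $\mathsf R_\mu(-z)$.

\subsection{Finite-Length Constraints}\label{sec:constraints}

By the \emph{bounded setting} we mean that $\|X\|^2\le Bn$ almost surely with $B\ge1$, that $\bl\in[0,1]^n$ is nonzero, and that $\mu$ is the empirical distribution of $\bl$. For $s,t\ge0$ consider the spectrum $s\one+t\bl$, and let
\begin{align*}
F(s,t)\triangleq\frac1nI(s\one+t\bl),\qquad
M(s,t)\triangleq\frac1n\sum_iM_i(s\one+t\bl),\qquad
N(s,t)\triangleq\frac1n\sum_i\lambda_iM_i(s\one+t\bl).
\end{align*}
Then $\partial_sF=M/2$ and $\partial_tF=N/2$ by the I-MMSE relationship. Define
\begin{align*}
\Delta\triangleq N-M\sigma(tM),\qquad
\bar\Delta\triangleq\int_0^1\!\!\int_0^2|\Delta(s,t)|\,\dd s\,\dd t,\qquad
\bar\epsilon\triangleq\int_0^3\!\!\int_0^3\epsilon(s\one+t\bl)\,\dd s\,\dd t .
\end{align*}
The next theorem says that the two derivatives of $F$ are tied together whenever the MI density concentrates. The one after it says that this relation determines $F$. They are proved in Sections~\ref{sec:pde} and \ref{sec:solve}.

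\begin{theorem}\label{thm:pde}
In the bounded setting, $\bar\Delta\le C\big(B^{5/4}\,\bar\epsilon^{\,1/4}+Bn^{-1/2}\big)$.
\end{theorem}

\begin{theorem}\label{thm:solve}
In the bounded setting, $\big|F(0,1)-\cR(F(\cdot,0),\mu)\big|\le2\sqrt{B\bar\Delta}$.
\end{theorem}

\subsection{General Signals and the MMSE}

For a general signal the MI density need not concentrate. In Section~\ref{sec:finite} we split the signal space into $\exp(O(n^{2/3}))$ cells on which it does. Revealing the cell costs $o(n)$ nats, and Theorem~\ref{thm:finite} follows.

Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}. Concavity of the MI gives the lower bound on the MMSE. It does not give the upper bound, because a zero eigenvalue cannot be decreased. For that bound we lower a small group of eigenvalues, estimate the error along their eigenvectors, and transfer the estimate to all other directions using \eqref{eq:rotation}.

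\section{Properties of MI and MMSE}\label{sec:properties}

\subsection{Linear Gaussian Channels}\label{sec:channel}

Let $\rho=\frac1n\E\|X\|^2<\infty$. The I-MMSE relationship \cite{GSV,PalV} gives $\partial I/\partial\lambda_i=M_i/2$. Each $M_i$ is non-increasing in every coordinate of $\bl$ by data processing. Hence, for $\bk\in\reals_+^n$,
\begin{align}
\frac12\sum_i\kappa_iM_i(\bl+\bk)\le I(\bl+\bk)-I(\bl)\le\frac12\sum_i\kappa_iM_i(\bl). \label{eq:concave}
\end{align}
The variable $(OX)_i$ has second moment $\rho$. Estimating it linearly from $Y_i$ gives the first bound below, and integration and Jensen's inequality give the second:
\begin{align}
M_i(\bl)\le\frac{\rho}{1+\rho\lambda_i},\qquad I(\bl)\le\frac n2\log(1+\rho\bar\lambda). \label{eq:linear}
\end{align}
In particular $M_i\le1/\lambda_i$. Since $\imath(\bl)-\imath(\bl\wedge L)$ is a conditional MI density, \eqref{eq:absi} yields
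\begin{align}
\E|\imath(\bl)-\imath(\bl\wedge L)|\le\frac12\sum_i\big(\log(\lambda_i/L)\big)_++2. \label{eq:trunc}
\end{align}

Under Assumption 3, the limit defining $I_X$ exists by subadditivity. By \eqref{eq:concave} and \eqref{eq:linear}, $I_X$ is continuous, concave, and non-decreasing, with $I_X(0)=0$, and its one-sided derivatives satisfy
\begin{align}
2I_X'(s)\le\rho/(1+\rho s). \label{eq:slope}
\end{align}

We also use the following result \cite{PalV,PP,RPD}. For a bounded random vector $Z$, the function $J(S)=I(Z;S^{1/2}Z+W)$ is smooth on positive definite matrices. If $\Sigma$ is the posterior covariance of $Z$ and $H$ is symmetric, then
\begin{align}
\frac{\dd}{\dd u}J(S+uH)\Big|_{u=0}=\frac12\E\tr(H\Sigma),\qquad
\frac{\dd^2}{\dd u^2}J(S+uH)\Big|_{u=0}=-\frac12\E\tr(H\Sigma H\Sigma). \label{eq:hessian}
\end{align}

\begin{proof}[Proof of Lemma~\ref{lem:rotation}]
The case $i=j$ is trivial. Both sides are continuous in $\bl$, so we may assume that $\Lambda=\diag(\bl)$ is positive definite and that $d=\lambda_i-\lambda_j\ne0$. Let $J_O$ be the function $J$ for the input $Z=OX$ with $O$ fixed. Let $Q_\theta$ be the rotation by $\theta$ in the plane of the coordinate vectors $e_i,e_j$, and put $S_\theta=Q_\theta^T\Lambda Q_\theta$. Since $J_O(S_\theta)=J_{Q_\theta O}(\Lambda)$ and $Q_\theta O$ is Haar distributed, $\E[J_O(S_\theta)]$ does not depend on $\theta$. At $\theta=0$,
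\begin{align*}
S'=\pm d\,(e_ie_j^T+e_je_i^T),\qquad S''=2d\,(e_je_j^T-e_ie_i^T).
\end{align*}
The derivatives in \eqref{eq:hessian} are bounded, so we may differentiate twice under the expectation:
\begin{align*}
0=\frac12\E\tr(S''K)-\frac12\E\tr(S'KS'K)=d\,(M_j-M_i)-d^2\,\E\big[K_{ii}K_{jj}+K_{ij}^2\big].
\end{align*}
Dividing by $d$ gives \eqref{eq:rotation}.
\end{proof}

\subsection{Properties of Replica Prediction}

The following three lemmas are proved in Appendix~\ref{app:replica}.

\begin{lemma}\label{lem:basic}
The function $\Psi_\mu$ is finite, nonnegative, convex, and non-increasing. It tends to zero at infinity and vanishes for $s\ge\bar\lambda$. For nonnegative, non-decreasing $f,g$ and $L>0$,
\begin{align}
0\le\cR(f,\mu)-\cR(f,\mu^L)\le\frac12\int\big(\log(\lambda/L)\big)_+\dd\mu, \label{eq:Rtrunc}
\end{align}
and if $\bar\lambda\le L$, then
\begin{align}
0\le\cR(f,\mu)\le f(L),\qquad|\cR(f,\mu)-\cR(g,\mu)|\le\sup_{s\le L}|f(s)-g(s)|. \label{eq:Rlip}
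\end{align}
\end{lemma}

\begin{lemma}\label{lem:dual}
Let $\mu$ be supported on $[0,L]$ with $\bar\lambda>0$, and let $h(z)=z\sigma(z)$. Then $h$ is concave on $\reals_+$ with slopes in $[0,L]$, and it is smooth with $h'>0$ on $[0,z_\infty)$. The function $\sigma$ is continuous and non-increasing with range $(0,\bar\lambda]$. For every $s>0$,
\begin{align}
\Psi_\mu(s)=\max_{z\ge0}\ \frac12\Big[\int_0^z\sigma(w)\,\dd w-sz\Big], \label{eq:dual}
\end{align}
and any $z$ with $\sigma(z)=s$ attains the maximum.
\end{lemma}

Write $\mu_k\to\mu$ if the measures converge weakly and their integrals of $\log(1+\lambda)$ converge to that of $\mu$.

\begin{lemma}\label{lem:stability}
Under Assumption 3, $\mu_k\to\mu$ implies $\IR(\mu_k)\to\IR(\mu)$. If $\mu$ is not a point mass, then the following also hold.
\begin{enumerate}[(i)]
\item The set $\cS$ is nonempty and compact in $(0,\infty]$. For each $s\in\cS$, the derivative $I_X'(s)$ exists and $2I_X'(s)=z_\mu(\tau)$ for some $\tau\in[0,\rho]$, with $s=s_\mu(\tau)$ if $\tau>0$. The extremes $\MR^\pm(\mu)$ are attained, and we define $\tau^\pm$ by $\MR^\pm(\mu)=z_\mu(\tau^\pm)$.
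\item If $\mu_k\to\mu$ and $\nu_k\to\mu$, then there is a bounded sequence $\tau_k\ge0$, with all limit points in $[\tau^-,\tau^+]$, such that for large $k$,
\begin{align}
\IR(\mu_k)-\IR(\nu_k)\le\frac12\int\log(1+\tau_k\lambda)\,\dd(\mu_k-\nu_k). \label{eq:envelope}
\end{align}
\item Let $\mu_{(t)}$ be the image of $\mu$ under $\lambda\mapsto t\lambda$. Then $\MR^-(\mu_{(t)})=\MR^+(\mu_{(t)})$ for all but countably many $t>0$.
\end{enumerate}
\end{lemma}

\subsection{Concentration of MI Density}

The next two lemmas are proved in Appendix~\ref{app:density}. The first shows that the MI density concentrates once the signal is fixed.

\begin{lemma}\label{lem:conc}
In the bounded setting, fix $x$ with $\|x\|^2\le Bn$ and let $d_x(s,t)=\frac1n\E[\imath(s\one+t\bl)\mid X=x]$. Then $d_x(s,0)=D_x(s)$, and $d_x$ is non-decreasing and $2B$-Lipschitz in each argument. For $(s,t)\in[0,3]^2$,
\begin{align*}
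\var\big(\imath(s\one+t\bl)\mid X=x\big)\le CB^2n .
\end{align*}
\end{lemma}

The second bounds the effect of revealing a function $T$ of the signal. We write $\imath^T$ and $D^T_X$ for the MI density and the pointwise MI function computed with the prior $P_{X\mid T}$.

\begin{lemma}\label{lem:side}
Let $X$ have finite second moment, and let $T=T(X)$ take finitely many values. Then, for every $\bl$,
\begin{align*}
\E|\imath(\bl)-\imath^T(\bl)|\le2H(T),\qquad
\E\sup_{s\ge0}|D_X(s)-D_X^T(s)|\le\frac{H(T)+1}n .
\end{align*}
\end{lemma}

\section{Proof of Theorem~\ref{thm:pde}}\label{sec:pde}

\subsection{Concentration of Posterior Variance}

\begin{lemma}\label{lem:postvar}
For $\bl,\bk\in\reals_+^n$ and $\eta>0$, the posterior covariance at $\bl$ satisfies
\begin{align*}
\E\Big|\sum_i\kappa_i\big(K_{ii}-M_i(\bl)\big)\Big|\le2\sum_i\kappa_i\big[M_i(\bl)-M_i(\bl+\eta\bk)\big]+\frac{2n}\eta\big[\epsilon(\bl)+\epsilon(\bl+\eta\bk)\big].
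\end{align*}
\end{lemma}

\begin{proof}
Let $Y$ be the observation with spectrum $\bl$, and define
\begin{align*}
Z=\sum_i\kappa_iK_{ii},\qquad G=\frac2\eta\,\E\big[\imath(\bl+\eta\bk)-\imath(\bl)\,\big|\,Y,O\big].
\end{align*}
By the chain rule, $\eta G/2$ is the MI of the channel with spectrum $\eta\bk$ when its input has the posterior distribution. A Gaussian input maximizes the MI for a given covariance, so
\begin{align*}
G\le\eta^{-1}\log\det\big(I_n+\eta\diag(\bk)K\big)\le Z .
\end{align*}
The triangle inequality now gives $\E|Z-\E Z|\le2(\E Z-\E G)+\E|G-\E G|$. By \eqref{eq:concave}, $\E G\ge\sum_i\kappa_iM_i(\bl+\eta\bk)$. By Jensen's inequality, $\E|G-\E G|\le\frac{2n}\eta[\epsilon(\bl)+\epsilon(\bl+\eta\bk)]$.
\end{proof}

Return to the bounded setting with spectrum $s\one+t\bl$. The random variables $V=\frac1n\sum_iK_{ii}$ and $U=\frac1n\sum_i\lambda_iK_{ii}$ lie in $[0,B]$ and have means $M$ and $N$. Define
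\begin{align*}
\Gamma(s,t)\triangleq B\,\E|V-M|+B\,\E|U-N|+n^{-2}\,\E\|K\|_F^2 .
\end{align*}
Apply Lemma~\ref{lem:postvar} with $\bk=\one$ and with $\bk=\bl$, and integrate over $[0,2]\times[0,1]$. The differences of $M$ and of $N$ telescope, so for $0<\eta\le1$,
\begin{align*}
\iint\big(\E|V-M|+\E|U-N|\big)\le6B\eta+8\bar\epsilon/\eta .
\end{align*}
The left-hand side is also at most $4B$, so optimizing over $\eta$ bounds it by $14\sqrt{B\bar\epsilon}$. Moreover, \eqref{eq:hessian} gives $\E\|K\|_F^2=-n\,\partial_sM$. Therefore
\begin{align}
\int_0^1\!\!\int_0^2\Gamma\,\dd s\,\dd t\le14B^{3/2}\,\bar\epsilon^{\,1/2}+B/n. \label{eq:Gamma}
\end{align}

\subsection{Final Steps in Proof of Theorem~\ref{thm:pde}}

Fix $s\ge0$ and $t\in(0,1]$. We claim that
\begin{align}
\Delta^2\le2B\,\Gamma. \label{eq:DeltaGamma}
\end{align}
Both $N$ and $M\sigma(tM)$ lie in $[0,M]$. Hence $|\Delta|\le M$, and we may assume $M>0$.

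Apply \eqref{eq:rotation} to the spectrum $s\one+t\bl$ and average over $j$. This gives
\begin{align}
M=M_i\,(1-tN+t\lambda_iM)+t\,\xi_i, \label{eq:avg}
\end{align}
where
\begin{align*}
\xi_i=\lambda_i\,\E[K_{ii}(V-M)]-\E[K_{ii}(U-N)]+\frac1n\sum_j(\lambda_i-\lambda_j)\,\E[K_{ij}^2].
\end{align*}
Since $K_{ii}\ge0$ and $V\le B$, we have $\frac1n\sum_i|\xi_i|\le\Gamma$.

By \eqref{eq:linear}, $M_i\le B/(1+tB\lambda_i)$, and thus
\begin{align}
tM\le z_\mu(tB)\le z_\mu(B)<z_\infty. \label{eq:range}
\end{align}
So $tM=z_\mu(\tau)$ for some $\tau\in(0,B]$. Put $w_i=1/(1+\tau\lambda_i)$. These weights lie in $[1/(2B),1]$ and have average $tM/\tau$. By \eqref{eq:zs}, $tM\sigma(tM)=1-tM/\tau$, so $1-tN=tM/\tau-t\Delta$. Equation \eqref{eq:avg} becomes
\begin{align*}
M=M_i\Big(\frac{tM}{\tau w_i}-t\Delta\Big)+t\,\xi_i .
\end{align*}
Multiply by $w_i$ and average over $i$. The term $tM^2/\tau$ appears on both sides and cancels, leaving
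\begin{align*}
\Delta\cdot\frac1n\sum_iw_iM_i=\frac1n\sum_iw_i\xi_i .
\end{align*}
It follows that $|\Delta|M\le2B\Gamma$, which gives \eqref{eq:DeltaGamma} because $|\Delta|\le M$.

By the Cauchy--Schwarz inequality, $\bar\Delta^2\le2\iint\Delta^2\le4B\iint\Gamma$. Theorem~\ref{thm:pde} now follows from \eqref{eq:Gamma}.

\section{Proof of Theorem~\ref{thm:solve}}\label{sec:solve}

Write $f(s)=F(s,0)$ and $h_t(z)=h(tz)/t=z\sigma(tz)$. By Lemma~\ref{lem:dual}, $h_t$ is concave with slope $h'(tz)\in[0,1]$, where we take the right derivative at a kink. Note that
\begin{align}
\int_0^1h_t(z)\,\dd t=\int_0^z\sigma(w)\,\dd w,\qquad\int_0^1h'(tz)\,\dd t=\sigma(z). \label{eq:hint}
\end{align}
Fix $\eta\in(0,1]$. Given $a\in(0,\eta]$ and a piecewise continuous $q:[0,1]\to[0,1]$, let
\begin{align*}
s_a(t)=a+\int_t^1q(u)\,\dd u\in(0,2],\qquad r=\int_0^1q(u)\,\dd u,\qquad E(a)=\int_0^1|\Delta(s_a(t),t)|\,\dd t .
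\end{align*}
Differentiating $F(s_a(t),t)$ and using $N=h_t(M)+\Delta$ yields
\begin{align}
\Big|F(a,1)-f(a+r)-\frac12\int_0^1\big[h_t(M)-q(t)M\big]\dd t\Big|\le\frac12E(a), \label{eq:sumrule}
\end{align}
where $M=M(s_a(t),t)$. We make two choices of $q$, and for each we verify that
\begin{align}
\int_0^\eta E(a)\,\dd a\le\bar\Delta. \label{eq:Ebound}
\end{align}
We also use that $F$ is non-decreasing and $(B/2)$-Lipschitz in $s$.

\subsection{Upper Bound}

Fix $z\ge0$ and let $q(t)=h'(tz)$, so that $r=\sigma(z)$. For each $t$ the map $a\mapsto s_a(t)$ is a translation, and \eqref{eq:Ebound} follows. Concavity gives $h_t(M)-qM\le h_t(z)-qz$. By \eqref{eq:hint}, \eqref{eq:sumrule}, and \eqref{eq:dual},
\begin{align*}
F(0,1)\le F(a,1)\le f(r)+\Psi_\mu(r)+\tfrac12\big(B\eta+E(a)\big).
\end{align*}
As $z$ varies, $r$ covers $(0,\bar\lambda]$. The infimum defining $\cR(f,\mu)$ may be restricted to this interval by Lemma~\ref{lem:basic}. Averaging over $a$ and then minimizing over $z$, we obtain
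\begin{align}
F(0,1)\le\cR(f,\mu)+\tfrac12\big(B\eta+\bar\Delta/\eta\big). \label{eq:upper}
\end{align}

\subsection{Lower Bound}

Let $s_a$ be the solution, backward in time, of
\begin{align*}
\dot s_a(t)=-b(s_a(t),t),\qquad s_a(1)=a,\qquad\text{where } b(s,t)\triangleq h'\big(tM(s,t)\big).
\end{align*}
By \eqref{eq:range} and Lemma~\ref{lem:dual}, $b$ is continuously differentiable on $(0,\infty)\times[0,1]$ with values in $(0,1]$. The solution therefore exists on $[0,1]$ and is differentiable in $a$. Since $M$ is non-increasing in $s$ and $h'$ is non-increasing, $\partial_sb\ge0$. Hence
\begin{align*}
\frac{\partial s_a(t)}{\partial a}=\exp\Big(\int_t^1\partial_sb(s_a(u),u)\,\dd u\Big)\ge1,
\end{align*}
and a change of variables for each $t$ gives \eqref{eq:Ebound}.

Now $q(t)=b(s_a(t),t)$ is the slope of $h_t$ at $M$. Concavity gives $h_t(M)-qM\ge h_t(z)-qz$ for every $z\ge0$. Integrating over $t$, maximizing over $z$, and using \eqref{eq:dual} and \eqref{eq:sumrule}, we find
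\begin{align*}
F(0,1)+\tfrac12B\eta\ge F(a,1)\ge f(r)+\Psi_\mu(r)-\tfrac12E(a)\ge\cR(f,\mu)-\tfrac12E(a).
\end{align*}
Averaging over $a$ and combining with \eqref{eq:upper} shows that $|F(0,1)-\cR(f,\mu)|\le\frac12(B\eta+\bar\Delta/\eta)$. Since $\bar\Delta\le2B$, we may take $\eta=\sqrt{\bar\Delta/(2B)}$, or let $\eta\to0$ if $\bar\Delta=0$. This proves Theorem~\ref{thm:solve}.

\section{Proof of Theorem~\ref{thm:finite}}\label{sec:finite}

Write $\mu=\mu_n$. If $A=0$, then the MI density is zero, and so is $\cR(D_X,\mu)$ because $D_x(s)\le\frac s{2n}\E\|x-X\|^2$. We therefore assume $\bl\ne0$.

\subsection{Bounded Signals and Spectra}

Consider the bounded setting, and put $k=\lceil n^{1/3}\rceil$ and $\beta=Bn^{-1/3}$. We group the signals $x$ according to the function $d_x$ of Lemma~\ref{lem:conc}, using the standard covering of Lipschitz functions \cite{KT}. Let $T(x)$ be the array of integers
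\begin{align*}
\Big\lfloor\frac k{6B}\,d_x\Big(\frac{3i}k,\frac{3j}k\Big)\Big\rfloor,\qquad0\le i,j\le k .
\end{align*}
Its corner entry is zero, and increasing $i$ or $j$ by one increases the entry by zero or one. Thus $T=T(X)$ takes at most $2^{(k+1)^2}$ values, and $H(T)\le Cn^{2/3}$. If $T(x)=T(x')$, then $d_x$ and $d_{x'}$ differ by at most $18B/k$ on $[0,3]^2$. Consequently, the function $c_T=\E[d_X\mid T]$ satisfies
\begin{align}
\sup_{[0,3]^2}|d_X-c_T|\le18\beta. \label{eq:cell}
\end{align}

Let $F_T$ and $\bar\epsilon_T$ be the quantities of Section~\ref{sec:constraints} for the prior $P_{X\mid T}$. Fix $(s,t)\in[0,3]^2$. By \eqref{eq:cell} and Lemmas~\ref{lem:conc} and \ref{lem:side}, both $\frac1n\imath$ and $\frac1n\imath^T$ are within $C\beta$ of $c_T$ in $L^1$. By Jensen's inequality, the same is true of $F_T=\E[\frac1n\imath^T\mid T]$. Hence
\begin{align}
\E[\bar\epsilon_T]\le C\beta,\qquad\E\big|\tfrac1n\imath(\bl)-F_T(0,1)\big|\le C\beta. \label{eq:step1}
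\end{align}
Apply Theorems~\ref{thm:pde} and \ref{thm:solve} to each conditional prior. By Jensen's inequality,
\begin{align}
\E\big|F_T(0,1)-\cR(F_T(\cdot,0),\mu)\big|\le C\big(B^{9/4}\beta^{1/4}+B^2n^{-1/2}\big)^{1/2}\le CB^{5/4}n^{-1/24}. \label{eq:step2}
\end{align}
Finally, $F_T(s,0)-c_T(s,0)=\E[D_X^T(s)-D_X(s)\mid T]$. Lemma~\ref{lem:side}, \eqref{eq:cell}, and \eqref{eq:Rlip} therefore give
\begin{align}
\E\big|\cR(F_T(\cdot,0),\mu)-\cR(D_X,\mu)\big|\le\E\sup_{s\le1}|F_T(s,0)-D_X(s)|\le C\beta. \label{eq:step3}
\end{align}
Adding \eqref{eq:step1}--\eqref{eq:step3} proves the second statement of the theorem.

\subsection{Final Steps in Proof of Theorem~\ref{thm:finite}}

Replacing $(A,X)$ by $(A/c,cX)$ leaves the MI density, $\cR(D_X,\mu)$, and $\snr$ unchanged. We may thus assume $\bar\lambda=1$, so that $\snr=\frac1n\E\|X\|^2=\rho$.

Let $L\ge1$. Since $\int(\log(\lambda/L))_+\dd\mu\le1/L$, the bounds \eqref{eq:trunc} and \eqref{eq:Rtrunc} allow us to replace $\bl$ by $\bl\wedge L$ at a cost of $1/L+2/n$.

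Next, let $T$ be the indicator of $\|X\|^2>L^2(1+\rho)n$. Markov's inequality gives $p\triangleq\Pr(T=1)\le L^{-2}$. By Lemma~\ref{lem:side} and \eqref{eq:Rlip}, replacing $(\imath,D_X)$ by $(\imath^T,D_X^T)$ costs at most $C/n$. On the event $T=0$, the bounded case applies after rescaling, with $B=L^3(1+\rho)$. On the event $T=1$, the normalized second moment of the signal is at most $\rho/p$. By \eqref{eq:absi}, \eqref{eq:linear}, and the bound $\cR(D_X^T,\mu^L)\le D_X^T(1)$, this event contributes at most
\begin{align*}
p\log(1+\rho/p)+2/n\le\sqrt{p\rho}+2/n\le\sqrt\rho/L+2/n .
\end{align*}
The total error is at most $C(1+\rho)^{5/4}\big(L^{15/4}n^{-1/24}+1/L\big)$. The choice $L=n^{1/114}$ proves Theorem~\ref{thm:finite}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Convergence of the MI}

We use Barron's form of the Shannon--McMillan--Breiman theorem \cite{Barron}: if a real stationary ergodic process $\{Z_i\}$ has joint densities, finite variance, and finite differential entropy rate, then $-\frac1n\log p(Z^n)$ converges almost surely to that rate.

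The process $Z_i=\sqrt sX_i+W_i$ meets these conditions, with entropy rate $I_X(s)+\frac12\log(2\pi e)$. Hence $\frac1n\imath(X^n;Z^n)\to I_X(s)$ almost surely. The means converge and the negative parts have mean at most $1/n$, so Scheff\'e's lemma gives convergence in $L^1$. Conditioning on $X^n$ shows that $D_{X^n}(s)\to I_X(s)$ in $L^1$. Since $D_{X^n}$ is monotone and $I_X$ is continuous, comparison on a finite grid gives
\begin{align}
\E\sup_{s\le L}|D_{X^n}(s)-I_X(s)|\to0\qquad\text{for every }L>0. \label{eq:SMB}
\end{align}

Apply Theorem~\ref{thm:finite}, conditionally on $\bl$, to the spectrum $\bl\wedge L$, for which $\snr\le L\rho$. With \eqref{eq:Rlip} and \eqref{eq:SMB}, this shows that $\frac1n\imath(\bl\wedge L)-\IR(\mu_n^L)\to0$ in $L^1$. By Lemma~\ref{lem:stability} and bounded convergence, $\IR(\mu_n^L)\to\IR(\mu^L)$ in $L^1$.

The functions $(\log(\lambda/L))_+$ and $\log(1+\lambda)$ differ by a bounded continuous function. Therefore Assumption 2, \eqref{eq:trunc}, and \eqref{eq:Rtrunc} imply
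\begin{align*}
\limsup_{n\to\infty}\E\big|\tfrac1n\imath(\bl)-\IR(\mu)\big|\le\int\big(\log(\lambda/L)\big)_+\dd\mu .
\end{align*}
Letting $L\to\infty$ proves part (i).

\subsection{Lower Bound on the MMSE}

For $\theta>0$, let $\nu_\theta$ be the image of $\mu$ under $\lambda\mapsto\lambda+\theta$. The spectra $\bl+\theta\one$ satisfy Assumption 2 with limit $\nu_\theta$. Take a sequence $\theta_k\to0$ and apply \eqref{eq:envelope} to the pair $(\mu,\nu_{\theta_k})$. By \eqref{eq:concave} and part (i), for large $k$,
\begin{align*}
\liminf_{n\to\infty}\cM_n\ge\frac2{\theta_k}\big[\IR(\nu_{\theta_k})-\IR(\mu)\big]
\ge\frac1{\theta_k}\int\log\Big(1+\frac{\theta_k\tau_k}{1+\tau_k\lambda}\Big)\dd\mu\ge\frac{z_\mu(\tau_k)}{1+\theta_k\tau_k}.
\end{align*}
Every limit point of the right-hand side is at least $z_\mu(\tau^-)=\MR^-(\mu)$.

\subsection{Upper Bound on the MMSE}

\subsubsection{Two reductions}
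The MMSE given the spectrum is at most $\rho$. By passing to almost surely convergent subsequences and using Fatou's lemma, it suffices to treat nonrandom spectra $\lambda_1\ge\dots\ge\lambda_n$ whose empirical distributions converge weakly to $\mu$. Convergence of the logarithmic moment will not be used.

Next, let $B=\rho+1$ and condition the signal on the event $\|X\|^2\le Bn$. By the $L^1$ ergodic theorem, the complement has vanishing probability and contributes $o(n)$ to $\E\|X\|^2$. The posterior mean for the conditioned prior has norm at most $\sqrt{Bn}$. Using it as an estimator in the original problem shows that $\cM_n$ is at most the normalized MMSE for the conditioned prior plus $o(1)$. By Lemma~\ref{lem:side}, part (i) remains valid for the conditioned prior. We work with that prior from now on.

\subsubsection{Lowering a group of eigenvalues}
Fix $\tau>\tau^+$. Choose $\theta>0$ with $2\theta\tau<1$ and $\mu((2\theta,\infty))>0$. Let $0<\alpha<\mu((2\theta,\infty))$ and $k=\lceil\alpha n\rceil$. For $y\ge0$, let $\bl^y$ be obtained from $\bl$ by setting its first $k$ entries equal to $y$.

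For large $n$ and $y\le2\theta$ we have $\bl^y\le\bl$, so it suffices to bound the MMSE at $\bl^y$. By tightness, $\lambda_{k+1}$ is bounded in $n$. Hence, for each $y\ge0$, the spectra $\bl^y$ satisfy Assumption 2. Their limit $\mu_{\alpha,y}$ is obtained by moving the top mass $\alpha$ of $\mu$ to the point $y$.

As $\alpha\to0$, both $\mu_{\alpha,\theta}$ and $\mu_{\alpha,0}$ converge to $\mu$. By \eqref{eq:envelope}, for all sufficiently small $\alpha$,
\begin{align}
\IR(\mu_{\alpha,\theta})-\IR(\mu_{\alpha,0})\le\frac\alpha2\log(1+\tau\theta)<\frac{\alpha\theta\tau}2. \label{eq:probe}
\end{align}
Fix such an $\alpha$. At the spectrum $\bl^y$, let $K'$ be the leading $k\times k$ block of $K$, and put $V_y=\frac1k\tr K'$ and $v(y)=\E[V_y]$. By \eqref{eq:concave}, $\frac12k\theta\,v(\theta)\le I(\bl^\theta)-I(\bl^0)$. Since $v$ is non-increasing, part (i) and \eqref{eq:probe} imply that for large $n$,
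\begin{align}
v(y)\le\tau\qquad\text{for all }y\ge\theta. \label{eq:vbound}
\end{align}

By Lemma~\ref{lem:postvar} and \eqref{eq:vbound}, for every $\eta>0$,
\begin{align*}
\int_\theta^{2\theta}\E|V_y-v(y)|\,\dd y\le2\eta\tau+\frac2{\alpha\eta}\int_\theta^{2\theta}\big[\epsilon(\bl^y)+\epsilon(\bl^{y+\eta})\big]\dd y .
\end{align*}
The last integrand tends to zero by part (i), and it is bounded by \eqref{eq:absi} and \eqref{eq:linear}. As $\eta$ is arbitrary, the left-hand side tends to zero. Also, \eqref{eq:hessian} gives $\E\|K'\|_F^2=-kv'(y)$, whose integral over $[\theta,2\theta]$ is at most $k\tau$. We can therefore choose $y=y_n\in[\theta,2\theta]$ such that
\begin{align}
\E|V_y-v(y)|+k^{-1}\,\E\|K'\|_F\to0. \label{eq:goody}
\end{align}

\subsubsection{Transfer to the other directions}
For this $y$, write $v=v(y)$ and average \eqref{eq:rotation} over $i\le k$. For $j>k$ we obtain
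\begin{align*}
M_j\big(1+(\lambda_j-y)v\big)=v+\zeta_j,\qquad
\zeta_j=(y-\lambda_j)\,\E\Big[(V_y-v)K_{jj}+\frac1k\sum_{i\le k}K_{ij}^2\Big].
\end{align*}
Because $K$ is positive semidefinite, $\sum_{i\le k}K_{ij}^2\le\|K'\|_{\mathrm{op}}K_{jj}\le\|K'\|_FK_{jj}$. Since $\tr K\le Bn$ and $|y-\lambda_j|$ is bounded, \eqref{eq:goody} gives $\frac1n\sum_{j>k}|\zeta_j|\to0$.

By \eqref{eq:vbound}, the factor $1+(\lambda_j-y)v$ is at least $1-2\theta\tau>0$, and
\begin{align*}
M_j\le\frac\tau{1+(\lambda_j-2\theta)\tau}+\frac{|\zeta_j|}{1-2\theta\tau}.
\end{align*}
The first $k$ directions contribute at most $k\tau$ to $\sum_jM_j$. It follows that
\begin{align*}
\limsup_{n\to\infty}\cM_n\le\alpha\tau+\int\frac\tau{1+(\lambda-2\theta)\tau}\,\dd\mu .
\end{align*}
Let $\alpha\to0$, then $\theta\to0$, and then $\tau\downarrow\tau^+$. The right-hand side tends to $z_\mu(\tau^+)=\MR^+(\mu)$, and Theorem~\ref{thm:main} is proved.

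\section{Conclusion}

The replica formula gives the limiting MI for orthogonally invariant matrices and ergodic signals at every signal-to-noise ratio, and it gives the limiting MMSE away from first-order phase transitions. The spectrum enters the proof through the single identity \eqref{eq:rotation}. We have not tried to optimize the exponents in Theorem~\ref{thm:finite}. The argument needs continuous rotations, so it does not cover structured ensembles such as subsampled Fourier matrices.

\appendices

\section{Proofs of Results on the Replica Prediction}\label{app:replica}

Let $\phi_\mu(s,\tau)$ be the expression inside the supremum in \eqref{eq:Psi}. By \eqref{eq:zs}, $s_\mu(\tau)$ is the mean of $\lambda$ under the probability measure proportional to $(1+\tau\lambda)^{-1}\mu(\dd\lambda)$. Its derivative is minus the covariance of $\lambda$ and $\lambda/(1+\tau\lambda)$ under that measure. Thus $s_\mu$ decreases from $\bar\lambda$ to $1/z_\infty$, and it does so strictly unless $\mu$ is a point mass. Direct computation gives
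\begin{align}
2\,\partial_\tau\phi_\mu=\frac{s_\mu(\tau)}{1+\tau s_\mu(\tau)}-\frac s{1+\tau s},\qquad
2\,\partial_s\phi_\mu=-\frac\tau{1+\tau s}. \label{eq:phi}
\end{align}
The supremum in \eqref{eq:Psi} is therefore attained at
\begin{align*}
\tau_\mu(s)\triangleq\sup\{\tau>0:s_\mu(\tau)>s\}\in[0,\infty],
\end{align*}
with the conventions $\sup\emptyset=0$ and $\phi_\mu(s,\infty)=\frac12\int\log(\lambda/s)\,\dd\mu$.

For $\tau\ge\tau_0>0$, the ratio in \eqref{eq:Psi} is at most $(\tau_0^{-1}+\lambda)/s$. Hence
\begin{align}
0\le\Psi_\mu(s)-\max_{\tau\le\tau_0}\phi_\mu(s,\tau)\le\frac12\log\Big(1+\frac1{\tau_0s}\Big). \label{eq:tau0}
\end{align}

\subsection{Proof of Lemma~\ref{lem:basic}}

Each $\phi_\mu(\cdot,\tau)$ is convex and non-increasing, and $\phi_\mu(s,0)=0$. Finiteness follows from \eqref{eq:tau0}. So does the limit at infinity, on letting $s\to\infty$ and then $\tau_0\to0$. Jensen's inequality gives $\phi_\mu(s,\tau)\le0$ for $s\ge\bar\lambda$.

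If $\bar\lambda\le L$ and $f$ is non-decreasing, the infimum in \eqref{eq:Psi} may therefore be restricted to $s\le L$. This gives \eqref{eq:Rlip}. Inequality \eqref{eq:Rtrunc} follows from
\begin{align*}
0\le\log\frac{1+\tau\lambda}{1+\tau(\lambda\wedge L)}\le\big(\log(\lambda/L)\big)_+ .
\end{align*}

\subsection{Proof of Lemma~\ref{lem:dual}}

The function $z_\mu$ is smooth on $[0,\infty)$ with positive derivative, and
\begin{align*}
h(z_\mu(\tau))=\int\frac{\tau\lambda}{1+\tau\lambda}\,\dd\mu,\qquad
h'(z_\mu(\tau))=\frac{\int\lambda(1+\tau\lambda)^{-2}\dd\mu}{\int(1+\tau\lambda)^{-2}\dd\mu}\in(0,L].
\end{align*}
The last ratio is again a tilted mean of $\lambda$. Its derivative in $\tau$ is $-2$ times the tilted covariance of $\lambda$ and $\lambda/(1+\tau\lambda)$, and so is nonpositive. Thus $h$ is concave and increasing on $[0,z_\infty)$. If $z_\infty<\infty$, then $\mu$ has no atom at zero, so $h$ increases to one at $z_\infty$ and stays there. Hence $h$ is concave on $\reals_+$. The claims about $\sigma=h/z$ follow from $h(0)=0$, $h'(0)=\bar\lambda$, and $h\le1$.

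Both sides of \eqref{eq:dual} vanish for $s\ge\bar\lambda$. If $s=\sigma(z)$, the maximum is attained at $z$ because $\sigma$ is non-increasing. It remains to show that
\begin{align*}
\Psi_\mu(\sigma(z))=\frac12\Big[\int_0^z\sigma(w)\,\dd w-z\sigma(z)\Big].
\end{align*}
Both sides are continuous and vanish at $z=0$. For $z\ne z_\infty$, the right-hand side has derivative $-\frac12z\sigma'(z)$. For $z=z_\mu(\tau)$, the left-hand side is $\phi_\mu(s_\mu(\tau),\tau)$, which has the same derivative by \eqref{eq:phi}. For $z>z_\infty$ it is $\frac12\int\log(\lambda z)\,\dd\mu$, with derivative $1/(2z)=-\frac12z\sigma'(z)$.

\subsection{Proof of Lemma~\ref{lem:stability}}

If $\mu_k\to\mu$, then $\int\log(1+\tau\lambda)\,\dd\mu_k$ converges for each $\tau$. By monotonicity and continuity of the limit, the convergence is uniform on bounded intervals. By \eqref{eq:tau0}, $\Psi_{\mu_k}\to\Psi_\mu$ uniformly on $[s_0,\infty]$ for every $s_0>0$. Since each $\Psi$ is non-increasing, restricting the infimum to $s\ge s_0$ changes $\IR$ by at most $I_X(s_0)$. Letting $s_0\to0$ proves $\IR(\mu_k)\to\IR(\mu)$.

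Now suppose that $\mu$ is not a point mass. Since $s_{\mu_k}\to s_\mu$ pointwise on $(0,\infty)$ and $s_\mu$ is strictly decreasing,
\begin{align}
s_k\to s\in(0,\infty]\quad\Longrightarrow\quad\tau_{\mu_k}(s_k)\to\tau_\mu(s). \label{eq:taucont}
\end{align}
In particular, $\tau_\mu$ is continuous. Also, $\Psi_\mu(0+)\ge\frac12\int\log(1+\tau\lambda)\,\dd\mu$ for every $\tau$, so $\Psi_\mu(0+)=\infty$.

\subsubsection{Proof of (i)}
The function $I_X+\Psi_\mu$ is continuous from $(0,\infty]$ to $[0,\infty]$ and diverges at zero. Thus $\cS$ is nonempty and compact. If $s=\infty$, the claims hold with $\tau=\tau_\mu(\infty)=0$.

For finite $s$, \eqref{eq:phi} shows that $-\frac12(s+1/\tau_\mu(s))^{-1}$ is a subgradient of $\Psi_\mu$ at $s$. It is continuous in $s$, so it is the derivative. At a finite minimizer we have $I_X'(s-)\le-\Psi_\mu'(s)\le I_X'(s+)$, and concavity forces equality. So $2I_X'(s)=(s+1/\tau)^{-1}$ with $\tau=\tau_\mu(s)$, and \eqref{eq:slope} gives $\tau\le\rho$. If $\tau>0$, then $s=s_\mu(\tau)$. In every case $2I_X'(s)=z_\mu(\tau_\mu(s))$, which is continuous on $\cS$ and attains its extremes.

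\subsubsection{Proof of (ii)}
For large $k$, the measure $\nu_k$ is not a point mass. Let $s_k$ minimize $I_X+\Psi_{\nu_k}$ and put $\tau_k=\tau_{\mu_k}(s_k)$. No subsequence of $s_k$ tends to zero, since along it we would have $\liminf\IR(\nu_k)\ge\Psi_\mu(0+)=\infty$. By uniform convergence, every limit point of $s_k$ lies in $\cS$. By \eqref{eq:taucont}, every limit point of $\tau_k$ in $[0,\infty]$ lies in $[\tau^-,\tau^+]$. In particular, $\tau_k$ is eventually bounded. For finite $s_k$,
\begin{align*}
\IR(\mu_k)-\IR(\nu_k)\le\Psi_{\mu_k}(s_k)-\Psi_{\nu_k}(s_k)\le\phi_{\mu_k}(s_k,\tau_k)-\phi_{\nu_k}(s_k,\tau_k),
\end{align*}
which is \eqref{eq:envelope}. If $s_k=\infty$, the first inequality gives \eqref{eq:envelope} with $\tau_k=0$.

\subsubsection{Proof of (iii)}
Since $\Psi_{\mu_{(t)}}(ts)=\Psi_\mu(s)$, the function
\begin{align*}
g(t)=\IR(\mu_{(t)})=\inf_{s}\{I_X(ts)+\Psi_\mu(s)\}
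\end{align*}
is concave. It is thus differentiable outside a countable set. Let $t$ be a point of differentiability, let $s$ minimize $I_X+\Psi_{\mu_{(t)}}$, and put $\tau=\tau_{\mu_{(t)}}(s)$. The function $u\mapsto I_X(us/t)+\Psi_\mu(s/t)$ touches $g$ from above at $u=t$. By (i),
\begin{align*}
2t\,g'(t)=2s\,I_X'(s)=\int\frac{\tau\lambda}{1+\tau\lambda}\,\dd\mu_{(t)},
\end{align*}
where the middle term is read as zero if $s=\infty$. The right-hand side is strictly increasing in $\tau$, so all minimizers have the same $\tau$.

\section{Proofs of Results on the MI Density}\label{app:density}

\subsection{Proof of Lemma~\ref{lem:conc}}

At $t=0$ the channel is a rotation of $\sqrt sX+W$, so $d_x(s,0)=D_x(s)$. Suppose that an observation with spectrum $\bk$ is added. By the chain rule, $nd_x$ increases by the expected divergence between $\normal(\diag(\bk)^{1/2}Ox,I_n)$ and the conditional law of the new observation given $(Y,O)$. That law is a mixture of Gaussians $\normal(\diag(\bk)^{1/2}Ox',I_n)$ with $\|x-x'\|^2\le4Bn$. By convexity, the divergence lies between $0$ and $2Bn\max_i\kappa_i$. This proves monotonicity and the Lipschitz bound.

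Let $\Lambda=\diag(s\one+t\bl)$, whose entries are at most $6$. Given $X=x$,
\begin{align*}
\imath=-\log\int\exp\Big(-\tfrac12\|\Lambda^{1/2}O(x-x')\|^2-\big\langle W,\Lambda^{1/2}O(x-x')\big\rangle\Big)P_X(\dd x').
\end{align*}
This is $\sqrt{24Bn}$-Lipschitz in $W$. By the Gaussian Poincar\'e inequality, its variance given $O$ is at most $24Bn$.

As a function of the orthogonal matrix $O$, the exponent is Lipschitz in the Frobenius norm with constant $C(Bn+\sqrt{Bn}\,\|W\|)$. Hence $g(O)=\E_W[\imath]$ is $CBn$-Lipschitz. Changing the sign of a row of $O$ does not change $g$, so we may take $O$ uniform on $SO(n)$. On that group, every $\ell$-Lipschitz function has variance at most $C\ell^2/n$ \cite[Theorem~5.17]{Meckes}. Thus $\var(g(O))\le CB^2n$, and the law of total variance finishes the proof.

\subsection{Proof of Lemma~\ref{lem:side}}

By Bayes' rule, $\imath-\imath^T=\log P(T\mid Y,O)-\log P(T)$. Its expected absolute value is at most $H(T\mid Y,O)+H(T)\le2H(T)$.

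For the second bound, let $Z_s=sX+\mathsf W_s$, where $\mathsf W$ is a standard Brownian motion in $\reals^n$. Fix a value $j$ with $p_j=\Pr(T=j)>0$, and define
\begin{align*}
\ell_s=\frac{\int\exp(\langle x,Z_s\rangle-s\|x\|^2/2)\,P_X(\dd x)}{\int\exp(\langle x,Z_s\rangle-s\|x\|^2/2)\,P_{X\mid T=j}(\dd x)}.
\end{align*}
On the event $T=j$ we have $n\big(D_X^T(s)-D_X(s)\big)=\E[\log\ell_s\mid X]$.

By the Cameron--Martin formula, $\ell_s$ is the likelihood ratio of the path $(Z_u)_{u\le s}$ under the two priors. Conditionally on $T=j$, it is therefore a positive continuous martingale with $\ell_0=1$. The maximal inequality gives $\Pr(\sup_s\log\ell_s\ge u\mid T=j)\le e^{-u}$. Since also $\ell_s\ge p_j$,
\begin{align*}
\E\Big[\sup_s|\log\ell_s|\ \Big|\ T=j\Big]\le1+\log(1/p_j).
\end{align*}
Jensen's inequality and averaging over $j$ give the claim.

\end{document}
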